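\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newtheorem*{rem}{Remark}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\R}{\mathcal R}
\newcommand{\V}{\mathcal V}

\title[Intervals of growth rates]{Intervals of growth rates for quotients of relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F65, 20F67, 20F69}
\keywords{Growth, relatively hyperbolic groups, small cancellation, right-angled Artin groups}

\begin{document}

\begin{abstract}
We prove that every real number slightly below the growth rate of a non-elementary relatively hyperbolic group is the growth rate of a relatively hyperbolic quotient. A similar statement holds for any growth tight action with a contracting element.

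If a group virtually embeds in a right-angled Artin group, we show that the growth rates of its quotients fill the whole interval between zero and its own growth rate. In particular, the exponential growth rates of $k$-generated groups are exactly the numbers in $[1,2k-1]$. The whole interval is also obtained for critical exponents of quotients of geometrically finite Kleinian groups. It is not obtained for hyperbolic groups in general.
\end{abstract}

\maketitle

\section{Introduction}
Adding relations to a group can only slow down its growth. For groups with some negative curvature, it is by now well understood that the growth rate does drop, and that the drop can be made small. This paper is about the values which the growth rate can take after the drop.

\subsection{Growth rates of quotients}
Let $G$ act properly by isometries on a proper geodesic space $(X,d)$ with basepoint $o$. For a normal subgroup $N$, the \textit{growth rate} of $G/N$ acting on $X/N$ is
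$$\delta_{G/N}=\limsup_{n\to\infty}\frac1n\log\sharp\{gN: d(o,go)\le n\}.$$
We always assume $\delta_G<\infty$. If $X$ is a Cayley graph, $\delta_{G/N}$ is the usual growth rate for the image of the generating set.

\begin{defn}
The \textit{quotient spectrum} of the action is $\Spec(G,X)=\{\delta_{G/N}:N\lhd G\}\subset[0,\delta_G]$. A quotient $G/N$ is \textit{proper} if $N$ is infinite. The action is \textit{growth tight} if $\delta_{G/N}<\delta_G$ for all proper quotients.
\end{defn}

Yang \cite[Theorems 1.2 and 1.4]{Y22} proved that a relatively hyperbolic group has relatively hyperbolic proper quotients whose growth rates tend to $\delta_G$. His result covers Cayley graphs, and cusp-uniform actions with the \textit{parabolic gap property}, which asks that $\delta_P<\delta_G$ for each maximal parabolic subgroup $P$. Earlier cases are due to Shukhov \cite{Shu}, Erschler \cite{Er} and Coulon \cite{Cou}. A convergent sequence of proper quotients was later found by He--Liu--Yang \cite{HLY} for all proper actions with a contracting element, and recently by Ding--Yang \cite{DY} for word metrics on acylindrically hyperbolic groups. For a growth tight action, these theorems say that $\delta_G$ is not isolated in the spectrum.

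\begin{question}
Which numbers belong to $\Spec(G,X)$?
\end{question}

Our first result replaces the convergent sequence by an interval.

\begin{thm}\label{A}
Suppose that a non-elementary group $G$ acts properly on $X$ with a contracting element, and that the action is growth tight. Then there is $\epsilon>0$ such that every $\sigma\in(\delta_G-\epsilon,\delta_G)$ is the growth rate of a proper quotient.

In particular, this holds if $G$ is a non-elementary relatively hyperbolic group and either $X$ is a Cayley graph, or the action is cusp-uniform with the parabolic gap property. In both cases the quotients can be taken relatively hyperbolic, and in the second they have the parabolic gap property.
\end{thm}

\begin{rem}
Growth tightness holds in these two cases, and for all statistically convex-cocompact actions with a contracting element \cite{Y14,Y19}. So the theorem also applies to CAT(0) groups with a rank-one element and to mapping class groups on Teichm\"uller space. When growth tightness fails, a proper quotient attains $\delta_G$ itself. Thus Theorem \ref{A} contains the main theorem of \cite{HLY} for $\delta_G<\infty$. We do not obtain an interval for all word metrics on acylindrically hyperbolic groups, the setting of \cite{DY}.
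\end{rem}

\subsection{The whole range}
The best conceivable answer to the question is $[0,\delta_G]$. Our second result gives this answer for a large class of groups, with no hypothesis on contracting elements.

\begin{thm}\label{B}
Let $G$ be a finitely generated group with a finite index subgroup that embeds in a right-angled Artin group. Let $X$ be any Cayley graph of $G$, or any proper geodesic space with a proper cocompact action of $G$. Then
$$\Spec(G,X)=[0,\delta_G].$$
\end{thm}

The hypothesis holds for virtually special groups \cite{HW}. These include free groups, surface groups, limit groups and cubulated hyperbolic groups \cite{Agol,Wise}.

Grigorchuk and de la Harpe \cite{GH1} raised the problem of describing the growth rates of groups with $k$ generators, and Erschler \cite{Er} showed that there are continuum many. To our knowledge, this set was not known to contain an interval. Theorem \ref{B} for a free group determines it.

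\begin{cor}
Let $k\ge2$. A real number $\omega$ equals $\lim_n(\sharp B(n))^{1/n}$ for the word balls of some group with $k$ generators if and only if $1\le\omega\le2k-1$.
\end{cor}

The corresponding problem for \textit{subgroups} of free and surface groups is treated in \cite{CLWY}. We next allow cusps.

\begin{thm}\label{C}
If a virtually compact special group $G$ has a cusp-uniform action on $X$ with the parabolic gap property, then $\Spec(G,X)=[0,\delta_G]$.
\end{thm}

A non-elementary geometrically finite Kleinian group is virtually compact special (\cite{Agol,Wise}, see \cite{AFW}), and it acts on the convex hull of its limit set as in Theorem \ref{C}. Dal'bo--Peign\'e--Picaud--Sambusetti \cite{DPPS} asked if the spectrum of such a group has a gap just below $\delta_G$, and \cite{Y22} showed that it does not. In fact it has no gap anywhere.

\begin{cor}
For a non-elementary geometrically finite group $G<\mathrm{PSL}_2(\mathbb C)$, every number in $[0,\delta_G]$ is the critical exponent of a quotient of $G$.
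\end{cor}

In the generality of Theorem \ref{A}, the whole range is false, and so is any fixed proportion of it.

\begin{prop}\label{D}
\begin{enumerate}
\item If $G$ is an infinite hyperbolic group with property (T) and $X$ is a Cayley graph, then $\Spec(G,X)$ misses $(0,c)$ for some $c>0$.
\item There is a relatively hyperbolic group $G$ which, for each $\eta>0$, has a Cayley graph whose spectrum misses $(0,(1-\eta)\delta_G)$.
\end{enumerate}
\end{prop}

\subsection*{Outline of the proofs}
For Theorem \ref{A} we place $\ell^3$ small cancellation relators of each large length $\ell$ inside a contracting free subgroup. Two inequalities between Poincar\'e series bound the effect of a relator $r$ above and below by $e^{-s|r|/2}$, up to a factor $|r|^2$. So each relator matters less than all the later ones together. A greedy choice then hits any nearby target, as in Kakeya's theorem on subsums of a series. The inequalities refine the insertion arguments used for growth tightness \cite{AL,Y14}, and use the path bending of \cite{DHS,CM}.

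Theorem \ref{B} starts from the inequality $\delta_{G/(N\cap N')}\le\delta_{G/N}+\delta_{G/N'}$. We construct finitely many quotients of tiny growth rate which jointly retain almost all the growth of $G$. Intersecting their kernels one at a time, we climb from $0$ to nearly $\delta_G$ in small steps. Repeating this inside a quotient gives exact values in the limit. The small quotients come from Grigorchuk's recursion \cite{Gri}, with a finite group attached as in \cite{BE,Bri}. Related groups of small growth rate appear in \cite{GH2}, and diagonal products of such groups in \cite{KP}. The new point is that these quotients can record reductions of long words modulo many small primes, and so together determine the words.

\subsection{Organization of the paper}
Section \ref{S2} collects preliminaries. Section \ref{S3} proves the two inequalities, and Section \ref{S4}, which is independent of it, constructs the small quotients. The results above are deduced in Section \ref{S5}.

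\section{Preliminaries}\label{S2}

\subsection{Notation and conventions}
The letter $C$ denotes a constant which may change from line to line.
\begin{enumerate}
\item A \textit{length} on $G$ is a symmetric subadditive function $|\cdot|\ge0$ with $|1|=0$ and finite balls $B(n)=\{g:|g|\le n\}$. An action gives the length $|g|=d(o,go)$. We put $d(x,y)=|x^{-1}y|$ for $x,y\in G$. A quotient carries the length $|gN|=\min_{n\in N}|gn|$.
\item A length is \textit{coarsely geodesic} if for some $c$ we have $B(kn)\subset B(n+c)^k$ for all integers $k,n\ge1$. This holds for cocompact actions and passes to quotients and finite index subgroups. Such a length is quasi-isometric to a word length.
\item For a homomorphism $\alpha$ defined on a finite index subgroup $G_0$, put
$$\delta(\alpha)=\limsup_{n\to\infty}\tfrac1n\log\sharp\,\alpha(B(n)\cap G_0).$$
Let $N(\alpha)$ be the intersection of the $G$-conjugates of $\ker\alpha$. A tuple of homomorphisms is viewed as one homomorphism on their common domain.
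\end{enumerate}

\begin{lem}\label{basic}
\begin{enumerate}
\item Restriction to a finite index subgroup does not change $\delta(\alpha)$, and $\delta(\alpha,\beta)\le\delta(\alpha)+\delta(\beta)$.
\item $\delta(\alpha)\le\delta_{G/N(\alpha)}\le[G:G_0]\,\delta(\alpha)$.
\item If the length is coarsely geodesic, then $\delta(\alpha)$ is a true limit, and $\delta_{G/\bigcup N_i}=\inf_i\delta_{G/N_i}$ for normal subgroups $N_1\le N_2\le\cdots$.
\end{enumerate}
\end{lem}
\begin{proof}
A bounded number of translates of $B(n+C)\cap G_0$ cover $B(n)$, which gives (1). For (2), apply (1) to the conjugates of $\alpha$. For (3), the function $b(n)=\sharp\,\alpha(B(n)\cap G_0)$ satisfies $b(kn)\le b(n+c)^k$. So the limit exists and equals $\inf_n\frac1n\log b(n+c)$. The size of a ball in $G/\bigcup N_i$ is the infimum of its sizes in the groups $G/N_i$, and the two infima commute.
\end{proof}

\subsection{A contracting free subgroup}
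A subset $Y\subset X$ is \textit{contracting} if geodesics staying far from $Y$ have uniformly bounded nearest point projections to $Y$. An element is contracting if its orbit is a contracting quasi-geodesic. If $x,y$ have distant projections to a contracting set, then $[x,y]$ passes near both projections. Conversely, a set admitting a coarse retraction with this property is contracting \cite[Proposition 2.9]{ACT}. Contracting systems with bounded intersection satisfy the projection axioms; see \cite{Y14,Y19,HLY}.

A non-elementary group with a contracting element has a maximal finite normal subgroup $E$ \cite{DGO}. Passing to $G/E$ acting on $X/E$ preserves $\delta_G$ and the hypotheses of Theorem \ref{A}, since geodesics and nearest points lift. So for that theorem we assume $E=1$.

\begin{lem}\label{free}
There is a proper malnormal subgroup $F<G$, free of rank three, whose orbit is contracting and quasi-isometrically embedded. In the two relatively hyperbolic cases, with peripheral structure $\mathcal P$, we can arrange that $G$ is hyperbolic relative to $\mathcal P\cup\{F\}$.
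\end{lem}
\begin{proof}
In the relatively hyperbolic cases, a free subgroup that can be added to $\mathcal P$ exists by \cite[Appendix B]{MOY}. It is malnormal. It is contracting in a Cayley graph because it is peripheral \cite[\S2.2]{Y22}. In a cusp-uniform action its orbit is quasi-convex, because it is relatively quasi-convex and has no parabolic elements.

In general, let $\mathcal Q$ be the projection complex on the translates of the axis of a contracting element, with large threshold. We use the following facts from \cite[\S\S3--4]{BBFS}. The graph $\mathcal Q$ is hyperbolic, and the action on it is acylindrical and non-elementary. The axes on which two vertices have large projection distance form the interior of a \textit{standard path} between them, and this path is a uniform quasi-geodesic. Each side of a triangle of standard paths lies in the other two, except for at most two vertices.

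By \cite[Proposition 5.13]{ABO} or \cite{MS}, $G$ has a malnormal free subgroup of rank two whose orbit in $\mathcal Q$ is quasi-isometrically embedded. Let $F$ be a malnormal rank three subgroup of it.

For $x\in X$ let $p(x)$ be an axis nearest to $x$. Then $x$ and $p(x)$ have close projections to every other axis. Put $O=p(o)$, and choose $f_x\in F$ with $f_xO$ nearest to $p(x)$ in $\mathcal Q$. Suppose that $f_x$ and $f_y$ are far apart. Let $f$ lie on the geodesic of $F$ between them, at a large fixed distance from $f_x$. By hyperbolicity, the middle of the standard path $[f_xO,fO]$ is far from $[p(x),f_xO]$ and from $[fO,p(y)]$. So it shares two interior vertices $Z,Z'$ with $[p(x),p(y)]$. Both geodesics $[x,y]$ and $[f_xo,fo]$ have large projections to $Z$ and $Z'$, and hence pass near the projection of $Z'$ to $Z$. Thus $[x,y]$ passes near $f_xo$, and likewise near $f_yo$. So $Fo$ is contracting. It is then quasi-convex, and hence quasi-isometrically embedded.
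\end{proof}

Fix $F$, a basis $\{a,b,t\}$ of it, and $\tau\in G\setminus F$. Elements of $F$ are identified with reduced words, but $|\cdot|$ always means the length in $G$. By malnormality and properness, the orbits of the left cosets of $F$ have bounded intersection.

Let $\mathbb V=G\sqcup G/F$. For a coset $Y$ and $V\in\mathbb V\setminus\{Y\}$, choose a nearest point projection $\pi_Y(V)\in Y$ of a point of $V$. We do this equivariantly, which is possible because $G$ acts freely on the pairs $(Y,V)$. Set
$$w_Y(U,V)=\pi_Y(U)^{-1}\pi_Y(V)\in F,\qquad d_Y(U,V)=|w_Y(U,V)|.$$
The words $w_Y(1,g)$ are the \textit{projection words} of $g$. There is $\theta\ge\max\{|a|,|b|,|t|,|\tau|\}$ with the following standard properties, for cosets $Y\ne Z$.
\begin{itemize}
\item[(P1)] $\min\{d_Y(Z,V),d_Z(Y,V)\}\le\theta$ for $V\ne Y,Z$, and $d_Y(Z,z)\le\theta$ for $z\in Z$.
\item[(P2)] Given $U,V$, only finitely many $Y$ have $d_Y(U,V)>\theta$.
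\item[(P3)] If $x,y\in G$ and $d_Y(x,y)>\theta$, then $d(x,\pi_Yx)+d_Y(x,y)+d(\pi_Yy,y)\le d(x,y)+\theta$. So $d_Y(x,y)\le d(x,y)+\theta$ always.
\item[(P4)] $|f|+|f'|\le|ff'|+\theta$ whenever the product $ff'$ is reduced.
\end{itemize}

\subsection{Chains}
A \textit{chain} from $x\in G$ to $y\in G$ is a sequence $x=Y_0,Y_1,\dots,Y_m,Y_{m+1}=y$, where $Y_1,\dots,Y_m$ are cosets, consecutive ones are distinct, and the \textit{labels} $f_i=w_{Y_i}(Y_{i-1},Y_{i+1})$ satisfy $|f_i|>4\theta$. Its \textit{width} is the supremum of $d_Z(Y_i,Y_{i+1})$ over all $i$ and all cosets $Z\ne Y_i,Y_{i+1}$. Fix $A\ge7\theta$.

\begin{lem}\label{chain}
\begin{enumerate}
\item The cosets of a chain are distinct. For $j<i<l$ we have $d_{Y_i}(Y_j,Y_{i-1})\le\theta$ and $d_{Y_i}(Y_{i+1},Y_l)\le\theta$.
\item If a coset $Z$ is not on the chain, then $d_Z(x,Y_i)\le\theta$ and $d_Z(Y_{i+1},y)\le\theta$ for some $i$. So $d_Z(x,y)$ is at most the width plus $2\theta$.
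\item For each $g\in G$ there is a chain $\mathcal C(g)$ from $1$ to $g$, of width at most $A+2\theta$, whose cosets all satisfy $d_Y(1,g)>A$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Induct on $i$. If $d_{Y_i}(Y_j,Y_{i-1})\le\theta$, then $d_{Y_i}(Y_j,Y_{i+1})>3\theta$. So $Y_j\ne Y_{i+1}$, and $d_{Y_{i+1}}(Y_j,Y_i)\le\theta$ by (P1). The other inequality is symmetric.

(2) For $1\le i\le m$ we have $d_{Y_i}(x,y)>2\theta$. By (P1), either $d_Z(Y_i,x)\le\theta$ or $d_Z(Y_i,y)\le\theta$. Take the least $i\ge0$ with $d_Z(Y_{i+1},y)\le\theta$.

(3) By (P2) there is a longest chain from $1$ to $g$ whose cosets satisfy $d_Y(1,g)>A$. Its labels have length more than $A-2\theta$. Suppose $d_Z(Y_i,Y_{i+1})>A+2\theta$, and insert $Z$ between $Y_i$ and $Y_{i+1}$. By (P1) the lengths of the neighboring labels change by at most $\theta$. So we get a longer chain, and $d_Z(1,g)>A$ by (1). This is a contradiction.
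\end{proof}

We shall use the shortening theorem of Clay--Mangahas.

\begin{prop}\cite[Proposition 3.2]{CM}\label{shorten}
Let $G$ act on a set $\mathbb V$ with invariant symmetric functions $d_V$ satisfying the triangle inequality, the first inequality of (P1), and (P2). Let $L$ be large enough. Let $R_V$ be subgroups fixing $V$, with $gR_Vg^{-1}=R_{gV}$ and $d_V(W,hW)\ge L$ for all $W\neq V$ and $1\ne h\in R_V$. Let $N=\langle R_V\rangle$.

Then $N$ has a conjugation invariant \textit{complexity}, with values in a well-ordered set, with the following property. If $n\in N$ and $nW\ne W$, there are $V$ and $h\in R_V$ such that $hn$ has smaller complexity than $n$, and either $V\in\{W,nW\}$ or $d_V(W,nW)>L/10$.
\end{prop}

We apply it with $d_x\equiv0$ and $R_x=1$ for points $x\in G$. For $W\in G$ and $n\ne1$, the vertex $V$ is then a coset, and $d_V(W,nW)>L/10$.

\section{Small cancellation and Poincar\'e series}\label{S3}
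Throughout this section $s\in[\delta_G/2,\delta_G]$, and $\ell_0$ is a large integer. No constant depends on $s$, on $\ell_0$, or on the sets $I,J$ below.

\subsection{The relators}
List the nonempty positive words in $a,b$ by increasing number of letters as $v_1,v_2,\dots$. For $\ell=\ell_0,\ell_0+1,\dots$ in turn, we build $\ell^3$ relators of \textit{level} $\ell$, each of the form
$$r=tv_n\,tv_{n+1}\cdots tv_{n'}\,t^j.$$
We append unused blocks $tv_i$ in order, stopping before the first one that would bring the length to $\ell$ or more. Then we take the least $j\ge1$ with $|r|\ge\ell$. Thus $\ell\le|r|\le\ell+\theta$. Let $\R$ be the set of all these relators.

Up to level $\ell$ only $O(\ell^5)$ blocks are used, so each has $O(\log\ell)$ letters. By (P4), $j=O(\log\ell)$ too. A word $tv_it$ occurs at most once among the cyclic words of $\R$, so no piece contains one. Hence
\begin{equation}\label{piece}
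|p|\le C\log|r|\quad\text{for every piece $p$ of $r\in\R$.}
\end{equation}
In particular $\R$ satisfies $C(6)$. For $I\subset\R$, let $K_I$ and $N_I$ be the normal closures of $I$ in $F$ and in $G$. Put
$$P_I(s)=\sum_{\bar g\in G/N_I}e^{-s|\bar g|}.$$
This series decreases as $I$ grows, and its critical exponent is $\delta_{G/N_I}$.

An \textit{arc} of $r$ is a subword of a cyclic permutation of $r^{\pm1}$. A word is \textit{$(I,c)$-short} if every arc $y$ of any $r\in I$ occurring in it has $|y|\le|r|/2+c$. We write \textit{$I$-short} for $(I,25\theta)$-short. A \textit{$B$-perturbation} of $f$ is the reduced form of $efe'$, where $e,e'\in F$ have length at most $B$. By (P4), a $B$-perturbation of an $(I,c)$-short word is $(I,c+2B+4\theta)$-short.

An \textit{$r$-word} is a reduced product $y_-yy_+$ in which $y$ is an arc of $r$, each $y_\pm$ is empty or an arc of some $r_\pm\in\R$, and
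$$|y_-|+|y|+|y_+|\ge\frac{|r|}2+\frac{|r_-|+|r_+|}3-26\theta.$$
Here $|r_\pm|$ is read as $0$ if $y_\pm$ is empty. A relator $r$ has at most $C|r|^2$ arcs, and $\sum_{r'\in\R}|r'|^2e^{-s|r'|/3}\le C$. Therefore
\begin{equation}\label{weight}
\sum_{w\text{ an $r$-word}}e^{-s|w|}\le C|r|^2e^{-s|r|/2}.
\end{equation}

\begin{lem}\label{ladder}
\begin{enumerate}
\item If $f$ is $I$-short and $f\ne f'\in fK_I$, then $f'$ contains an arc $y$ of some $r\in I$ with $|y|\ge\frac25|r|$. In particular $|f'|\ge\ell_0/3$.
\item Suppose that $f,f'$ are $(I\cup J)$-short and congruent modulo $K_{I\cup J}$. If $f$ contains no $r$-word with $r\in J$, then they are congruent modulo $K_I$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1) we may assume that $f'$ is $I$-short. In both parts, take a reduced van Kampen diagram with sides $f$ and $f'$. By \cite[Theorem 9.4]{MW}, a $C(6)$ disc diagram is a single vertex or cell, is a ladder with a spur or shell at each end, or has at least three spurs and shells. Here a shell is a cell whose boundary is one outer path together with at most three pieces. By \eqref{piece} and shortness, such an outer path lies in neither $f$ nor $f'$. So every spur or shell contains one of the two corners, and the diagram is a single cell or a ladder from one corner to the other.

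Thus the boundary of a cell labeled $r$ consists of an arc $y$ in $f$, an arc $y'$ in $f'$, and two possibly empty pieces $p_\pm$ shared with the neighboring cells. Cyclic permutation changes $|r|$ by at most $\theta$, so shortness gives
$$|y|,\ |y'|\ \ge\ |r|/2-26\theta-|p_-|-|p_+|\ \ge\ \tfrac25|r|.$$
This proves (1). If $p_\pm$ is nonempty, the neighboring cell, labeled $r_\pm$, meets $f$ in an arc $y_\pm$ adjacent to $y$. We have $|y_\pm|\ge\frac25|r_\pm|$ and $|p_\pm|\le|r_\pm|/15$. So $y_-yy_+$ is an $r$-word in $f$. In (2), therefore, no cell is labeled by a relator in $J$.
\end{proof}

\subsection{Lifting equalities from the quotient}
Call $g\in G$ \textit{$I$-reduced} if its projection words are $(I,15\theta)$-short. Their $2\theta$-perturbations are then $I$-short.

\begin{lem}\label{taut}
If $g$ is shortest in $gN_I$, then its projection words are $(I,3\theta)$-short.
\end{lem}
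\begin{proof}
Let $w$ be a projection word with $|w|>\theta$. By (P3), $g=pwq$ with $|p|+|w|+|q|\le|g|+\theta$. So $|w|\le|wk|+\theta$ for all $k\in K_I$. Suppose $w=w_1yw_2$, where $yy'^{-1}$ is a cyclic permutation of $r^{\pm1}$ and $r\in I$. Comparing $w$ with $w_1y'w_2$ and using (P4) gives $|y|\le|y'|+3\theta$. Also $|y|+|y'|\le|r|+2\theta$.
\end{proof}

For $Y=gF$ put $R_Y=gK_Ig^{-1}$. Lemma \ref{ladder}(1) with $f=1$ shows that Proposition \ref{shorten} applies with $L=\ell_0/3$. To \textit{bend} a chain at $Y_i$ by $h\in R_{Y_i}$ is to apply $h$ to all later terms. This replaces $f_i$ by an element of $f_iK_I$, which can be prescribed. It preserves the other labels and the width. In terms of the factorization
$$x^{-1}y=u_0f_1u_1\cdots f_mu_m$$
given by the points $\pi_{Y_i}(Y_{i\mp1})$, bending changes $f_i$ and nothing else.

If $g$ is $I$-reduced, the labels of $\mathcal C(g)$ are $I$-short by Lemma \ref{chain}(1). So after any sequence of bendings, each changed label has length at least $\ell_0/3$, and we still have a chain.

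\begin{lem}\label{lift}
If $g,g'$ are $I$-reduced and $gN_I=g'N_I$, then $\mathcal C(g')$ can be bent into a chain from $1$ to $g$.
\end{lem}
\begin{proof}
Bend $\mathcal C(g)$ and $\mathcal C(g')$ into chains $\mathcal C,\mathcal C'$ ending at $z,z'$, so that $n=z'z^{-1}\in N_I$ has least complexity. Suppose $n\ne1$, and take $Y$ and $h\in R_Y$ from Proposition \ref{shorten}. Then $d_Y(1,z)$ or $d_Y(1,z')$ exceeds $L/20>A+4\theta$. By Lemma \ref{chain}(2), $Y$ lies on $\mathcal C$ or $\mathcal C'$. Bending $\mathcal C'$ by $h$ replaces $n$ with $hn$, and bending $\mathcal C$ by $h^{-1}$ replaces it with the conjugate $nh$. Either lowers the complexity. So $z=z'$.

Among pairs with a common endpoint, choose one in which $\mathcal C$ has the fewest changed labels. If the label at $Y$ is changed, then $d_Y(1,z)\ge\ell_0/3-2\theta$, so $Y$ also lies on $\mathcal C'$. Bending both chains at $Y$ by the same element restores this label and keeps the endpoints equal. Hence no label is changed, and $z=g$.
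\end{proof}

\subsection{Two inequalities}
Let $I,J\subset\R$ be disjoint.

\begin{prop}\label{upper}
There is $\kappa>0$ such that
$$P_{I\cup J}(s)\sum_{r\in J}|r|^2e^{-s|r|/2}\le\kappa\quad\text{and}\quad P_{I\cup J}(s)<\infty\quad\Longrightarrow\quad P_I(s)<\infty.$$
\end{prop}
\begin{proof}
Choose a shortest representative for each element of $G/N_I$. Call it \textit{safe} if none of its projection words contains an $r$-word with $r\in J$. By Lemma \ref{taut}, a safe representative is $(I\cup J)$-reduced.

Suppose that safe representatives $g,g'$ agree modulo $N_{I\cup J}$. Bend $\mathcal C(g')$ to end at $g$, using Lemma \ref{lift} for $I\cup J$. Let $f$ be an old label and $f^*$ the new one. By Lemma \ref{chain}(1), $f^*=ewe'$ with $w$ a projection word of $g$ and $|e|,|e'|\le\theta$. The word $e^{-1}fe'^{-1}$ is a $2\theta$-perturbation of a projection word of $g'$, and is congruent to $w$ modulo $K_{I\cup J}$. Lemma \ref{ladder}(2) gives $f^*\in fK_I$. Hence $gN_I=g'N_I$. So the safe representatives contribute at most $P_{I\cup J}(s)$ to $P_I(s)$.

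If $g$ is not safe, then (P3) and (P4) give $g=uwv$, with $w$ an $r$-word for some $r\in J$ and $|u|+|w|+|v|\le|g|+3\theta$. In particular $|u|,|v|\le|g|-1$. Let $S_n$ be the part of $P_I(s)$ coming from elements of length at most $n$, so $S_{-1}=0$. By \eqref{weight},
$$S_n\le P_{I\cup J}(s)+WS_{n-1}^2,\qquad W=C\sum_{r\in J}|r|^2e^{-s|r|/2}.$$
If $4WP_{I\cup J}(s)\le1$, induction gives $S_n\le2P_{I\cup J}(s)$ for all $n$.
\end{proof}

\begin{prop}\label{lower}
If $P_I(s)<\infty$, then $P_{I\cup J}(s)\sum_{r\in J}e^{-s|r|/2}\le C$.
\end{prop}
\begin{proof}
For every $g\in G$ there is $\tau_g\in\{1,\tau\}$ with $d_F(1,\tau_g^{-1}g)\le6\theta$. Indeed, if $d_F(1,g)>6\theta$, then $d_F(\tau F,g)>\theta$, and (P1), (P3) give $d_{\tau F}(\tau,g)\le4\theta$.

For $r\in J$ let $y_r$ be the first prefix of $r$ with $|y_r|\ge|r|/2+50\theta$. An $8\theta$-perturbation of $y_r$ is not $J$-short. By \eqref{piece}, it determines $r$, and it contains no arc of any $r'\in I$ of length $\frac25|r'|$ or more. So Lemma \ref{ladder}(1) gives:
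\begin{itemize}
\item[$(*)$] an $I$-short word congruent modulo $K_I$ to an $8\theta$-perturbation of $y_r$ is equal to it.
\end{itemize}

Let $u$ and $g$ range over sets of shortest representatives for $G/N_{I\cup J}$ and $G/N_I$ respectively, and let $r\in J$. Put
$$z=u\,\tau_{u^{-1}}\,y_r\,\tau_g^{-1}g,\qquad Y=u\tau_{u^{-1}}F.$$
Then $|z|\le|u|+|r|/2+|g|+C$. It suffices to show that $(u,r,g)\mapsto zN_I$ has bounded fibers. Summing then gives $P_{I\cup J}(s)\,(\sum_Je^{-s|r|/2})\,P_I(s)\le CP_I(s)$.

The word $w_Y(1,z)$ is a $6\theta$-perturbation of $y_r$, and $d(\pi_Y(1),u)\le7\theta$. Apply Lemma \ref{chain}(2) to the chain $1,Y,z$ and a coset $Z\ne Y$. If $d_Z(1,Y)\le\theta$, then $w_Z(1,z)$ is a $4\theta$-perturbation of a projection word of $g$. Otherwise $d_Z(Y,z)\le\theta$, and it is a $4\theta$-perturbation of a projection word of $u$. By Lemma \ref{taut}, $z$ is $I$-reduced. Using Lemma \ref{chain}(1) we also get:
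\begin{itemize}
\item[$(**)$] if $Z$ precedes $Y$ on a chain from $1$ to $z$, then $w_Z(1,z)$ is $J$-short.
\end{itemize}

Now let $(u',r',g')$ give $z'$ and $Y'$, with $z'N_I=zN_I$. Bend $\mathcal C(z')$ into a chain $\mathcal C^*$ ending at $z$. By Lemma \ref{chain}(2), $Y'$ lies on $\mathcal C(z')$ and $Y$ lies on $\mathcal C^*$. At cosets in the same position on these two chains, the projection words of $z'$ and $z$ agree modulo $K_I$ up to a $2\theta$-perturbation. So by $(*)$ and $(**)$, $Y'$ does not come in an earlier position than $Y$, nor $Y$ in an earlier position than $Y'$.

Thus the positions agree, and $(*)$ gives $r=r'$. The points where the two chains enter $Y'$ and $Y$ agree modulo $N_I$, and lie within $8\theta$ of $u'$ and $u$ respectively. This leaves boundedly many choices for $u'$. Finally $u'$, $r'$ and $\tau_{g'}$ determine $g'N_I$.
\end{proof}

\section{Quotients of small growth}\label{S4}
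In this section all lengths are coarsely geodesic. Let $\V$ be the class of finitely generated groups which virtually embed in a right-angled Artin group. It contains the finitely generated virtually free groups. It is closed under finite products, finitely generated subgroups and finite index overgroups. So $G/N(\psi)\in\V$ whenever $\psi$ takes values in a group of $\V$. Our goal is the following.

\begin{prop}\label{pieces}
Let $G\in\V$ and $\eta,\epsilon>0$. There are $N_1,\dots,N_m\lhd G$ with $G/N_i\in\V$ and $\delta_{G/N_i}\le\epsilon$ for all $i$, such that $\delta_{G/(N_1\cap\dots\cap N_m)}\ge\delta_G-\eta$.
\end{prop}

\subsection{Markers in trees}
The next lemma is a variant of the extension lemma of \cite{Y19}, with connectors taken in a normal subgroup.

\begin{lem}\label{marker}
Let $G$ act on a simplicial tree $T$ without inversions, with kernel $Z$. Let $M\lhd G$ have an image in $\mathrm{Aut}(T)$ which is not cyclic and acts freely and minimally. Assume that $Z$ is the pointwise stabilizer of a nondegenerate segment $S$. Then there are a finite set $\Delta\subset M$ and $C>0$ such that the following holds.

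For each $n\ge1$ there are a finite subtree $T_n$ and a rule which assigns to each sequence $u_1,\dots,u_k\in B(n)$ an element $\hat u=u_1c_1\cdots u_kc_k$ with $c_i\in\Delta$. If $\varphi:G\to Q$ is a homomorphism, and some $\varphi$-equivariant simplicial map $q$ from $T$ to a $Q$-tree is injective on $T_n$, then at most $(Cn)^k$ sequences $(u_1Z,\dots,u_kZ)$ give the same value $\varphi(\hat u)$.
\end{lem}
\begin{proof}
Fix a vertex $o$. The segment $S$ lies on the axis of an element of $M$. Take three conjugates of this element whose axes have no common ends, and let $\Delta$ consist of their $N$-th powers. There is $D$, independent of $N$, such that for each vertex $x$ at most one $c\in\Delta$ has Gromov product $(x,co)_o>D$, and at most one has $(x,c^{-1}o)_o>D$. For large $N$, each $[o,co]$ contains a translate $S_c$ of $S$ at distance more than $2D$ from both ends.

Put $h_i=u_1c_1\cdots c_{i-1}u_i$, and choose $c_i$ inductively with
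$$(h_i^{-1}o,c_io)_o\le D,\qquad (c_i^{-1}o,u_{i+1}o)_o\le D\qquad(u_{k+1}=1).$$
Passing from $[o,h_io]$ to $[o,h_ic_io]$, and then to $[o,h_{i+1}o]$, cancels a length at most $D$ each time. So $[o,\hat uo]$ contains the segments $h_iS_{c_i}$ in order.

Let $T_n$ be spanned by $o$ and the segments $u[o,co]$ and $c'u[o,co]$, for $c,c'\in\Delta$ and $u\in B(n)$. Cut $[o,\hat uo]$ at the far end of each $h_iS_{c_i}$. The part ending with $h_{i+1}S_{c_{i+1}}$ is $h_i\gamma_i$ for a path $\gamma_i\subset T_n$, where $h_0=1$. Any two consecutive edges of $[o,\hat uo]$ lie in a translate of $T_n$. So $q$ maps $[o,\hat uo]$ to a geodesic, and this geodesic is determined by $\varphi(\hat u)$.

Fix the $c_i$ and the lengths of the $\gamma_i$, for which there are at most $(Cn)^k$ choices. Then $\varphi(\hat u)$ determines each path $q(h_i\gamma_i)$. If $h_iZ$ is known, this determines $h_i\gamma_i$, since $q$ is injective on $h_iT_n$. We then know the oriented segment $h_{i+1}S_{c_{i+1}}$, and hence $h_{i+1}Z$. So all $u_iZ$ are determined.
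\end{proof}

\subsection{Reduction to free groups}
Let $A_\Gamma$ be a right-angled Artin group, $v$ a vertex of $\Gamma$, and $\rho:A_\Gamma\to A_{\Gamma-v}$ the retraction killing $v$.

\begin{lem}\label{raag}
Let $\alpha$ be any homomorphism on $G$, let $\varphi:G\to A_\Gamma$, and let $\eta>0$. There is a homomorphism $\bar\varphi$ from $G$ to a virtually free group with $\delta(\alpha,\rho\varphi,\bar\varphi)\ge\delta(\alpha,\varphi)-\eta$.
\end{lem}
\begin{proof}
Put $\beta=(\alpha,\rho\varphi)$ and $M=\ker\beta$. The group $A_\Gamma$ is the HNN extension of $A_{\Gamma-v}$ in which $v$ centralizes $H=A_{\mathrm{lk}(v)}$. The group $\varphi(M)\le\ker\rho$ acts freely on the Bass--Serre tree. If it is cyclic, then $\sharp\,\varphi(M\cap B(2n))=O(n)$, so $\delta(\beta)=\delta(\alpha,\varphi)$ and $\bar\varphi$ may be trivial. Otherwise let $T$ be its minimal subtree. It is $G$-invariant. Let $Z$ be the kernel of the action of $G$ on $T$.

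We check the hypothesis on segments. The subgroup $H$ consists of the elements that commute with $v$ and have $v$-exponent sum zero. Centralizers in the linear group $A_\Gamma$ satisfy the descending chain condition. So some nondegenerate segment $S\subset T$ has minimal pointwise stabilizer in $\varphi(G)$. An element $z$ of this stabilizer fixes every segment containing $S$, and hence the half-tree $T^+$ beyond $S$.

If $z$ fixes $x$ and $mx$ with $m\in\varphi(M)$, then $zmz^{-1}x=mx$, so $z$ commutes with $m$ by freeness. Thus $z$ commutes with all elements of $\varphi(M)$ whose axes lie in $T^+$. These generate $\varphi(M)$. Indeed, there is one such element $m_0$, and any $m$ not commuting with $m_0$ has $m_0^jmm_0^{-j}$ of this kind for large $j$. So the elliptic element $z$ fixes all axes pointwise, and their union is $T$.

Apply Lemma \ref{marker} with $n+c$ in place of $n$. As a retract of a residually finite group, $H$ is separable in $A_{\Gamma-v}$. So there is a finite quotient $\bar A$ of $A_{\Gamma-v}$ for which the map to the Bass--Serre tree of
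$$Q=\langle\bar A,v\mid[v,\bar H]=1\rangle$$
is locally injective, hence injective, on $T_{n+c}$. The group $Q$ is virtually free. Let $\bar\varphi:G\to Q$ be the induced map.

Write $g\in B(kn)$ as $u_1\cdots u_k$ with $u_i\in B(n+c)$. Then $|\hat u|\le k(n+C)$ and $\beta(\hat u)=\beta(g)$, while $\bar\varphi(\hat u)$ leaves at most $(Cn)^k$ choices for $gZ$. Since $\varphi(M\cap Z)=1$, the pair $(\beta(g),gZ)$ determines $(\alpha,\varphi)(g)$. Letting $k\to\infty$ gives
$$n\,\delta(\alpha,\varphi)\le\log(Cn)+(n+C)\,\delta(\beta,\bar\varphi).$$
Take $n$ large.
\end{proof}

\subsection{Grigorchuk's recursion}
We now use the letters $a,b,c,d$ for Grigorchuk's generators. Let $V=\{1,b,c,d\}$ be the Klein four-group. For a finite group $E$ put
$$\Lambda_E=\langle a\mid a^2\rangle*(V\times E).$$
Let $\nu(g)$ be the number of syllables from $V\times E$ in the normal form of $g$. Let $\vartheta$ be the automorphism of $V\times E$ which fixes $E$ and sends $b\mapsto c\mapsto d\mapsto b$. Let $p:V\times E\to\langle a\rangle$ have kernel $\{1,d\}\times E$.

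Define $\Lambda_E\to\Lambda_E\wr\mathrm{Sym}\{0,1\}$ by sending $a$ to the transposition and $x\in V\times E$ to $(p(x),\vartheta(x))$. Iterating $3j$ times gives a homomorphism
$$\Psi_j:\Lambda_E\to\Lambda_E\wr\mathrm{Sym}(\{0,1\}^{3j}).$$
Its target lies in $\V$. The coordinates $g_\omega$ of $\Psi_j(g)$ are the \textit{sections} of $g$.

\begin{lem}\label{grig}
\begin{enumerate}
\item For fixed $j$ and $E$,
$$\limsup_{n\to\infty}\tfrac1n\log\sharp\,\Psi_j\{g:\nu(g)\le n\}\le(2/3)^j\log(4\,\sharp E).$$
\item There is a word $w_j$ in $a,b,c,d$, with at most $2\cdot27^j$ letters and independent of $E$, such that $\Psi_j(x_1w_j\cdots x_kw_j)$ determines the sequence $x_1,\dots,x_k\in E$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This is Grigorchuk's contraction argument. Represent $g$ by the string $(x_1,\dots,x_n)$, where $g=a^{\varepsilon}x_1ax_2\cdots ax_na^{\varepsilon'}$ and $n=\nu(g)$. We allow trivial entries in strings. After one step of the recursion, the two sections are represented by $(\vartheta x_1,\vartheta x_3,\dots)$ and $(\vartheta x_2,\vartheta x_4,\dots)$, except that $\vartheta x_{i-1}$ and $\vartheta x_{i+1}$ merge into one entry when $p(x_i)=1$. So every interior entry in $\ker p$ causes one merger.

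Let $m$ be the number of mergers in three steps. At most $2m$ original entries take part in a merger in the first two steps. Any other original entry $x$ appears as $x,\vartheta x,\vartheta^2x$ at depths $0,1,2$, and one of these lies in $\ker p$. There it causes a merger, unless it is one of the at most $14$ end entries of the seven strings. Hence $m\ge n-2m-14$, and at most $n-m\le\frac23n+5$ entries remain. By induction,
$$\sum_\omega\nu(g_\omega)\le(2/3)^j\nu(g)+C_j.$$
The number of elements of the wreath product with $\sum_\omega\nu(g_\omega)\le N$ is at most a polynomial in $N$ times $(4\,\sharp E)^N$.

(2) Consider the substitution $a\mapsto aca$, $b\mapsto d$, $c\mapsto b$, $d\mapsto c$. The image of any word $w$ fixes the vertex $1$ and has section $w$ there. Let $w_j$ be the image of $ba$ under $3j$ iterations. It fixes $1^{3j}$ with section $ba$, and $x\in E$ fixes $1^{3j}$ with section $x$. So the given product has section $(x_1b)a\cdots(x_kb)a$ at $1^{3j}$, and this is a normal form.
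\end{proof}

\subsection{Replacing a free group by small quotients}

\begin{lem}\label{replace}
Let $\alpha$ be any homomorphism on $G$, let $\varphi$ be a homomorphism from $G$ to a free group $F$, and let $\eta>0$. There is a finite index subgroup $G_1$ with the following property. For every $\epsilon>0$ there is a finite tuple $\psi=(\psi_i)$ of homomorphisms from $G_1$ to groups in $\V$, such that $\delta(\psi_i)\le\epsilon$ and $\delta(\alpha,\psi)\ge\delta(\alpha,\varphi)-\eta$.
\end{lem}
\begin{proof}
Assume that $\varphi$ is onto, and let $M=\ker\alpha$. If $\varphi(M)$ is cyclic, then $\delta(\alpha)=\delta(\alpha,\varphi)$ as before, and no $\psi_i$ is needed. Otherwise we use M. Hall's theorem that a finitely generated subgroup of $F$ is a free factor of a finite index subgroup. After passing to a finite index subgroup of $G$, we may assume that a basis of $F$ contains two elements $e_1,e_2\in\varphi(M)$. Fix lifts $\tilde e_1,\tilde e_2\in M$.

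Let $\chi$ map $F$ onto $D_\infty=\langle e_1,e_2\mid e_1^2,e_2^2\rangle$ by killing the other basis elements. The Schreier graph $\Theta$ of $\ker\chi$ is a line of double edges labeled alternately $e_1$ and $e_2$, with loops for the other basis elements.

\smallskip\noindent\textbf{Step 1.} \textit{There are a finite connected subgraph $\Theta'\ni1$, with fundamental group $F'<F$, and maps $g\mapsto\hat g$ on $B(N)$ for all $N\ge1$, such that}
\begin{equation}\label{code}
\alpha(\hat g)=\alpha(g),\qquad\varphi(\hat g)\in F',\qquad|\hat g|\le(1+\eta)N+C,
\end{equation}
\textit{and $\varphi(\hat g)$ leaves at most $Ce^{\eta N}$ choices for $\varphi(g)$. Here $C$ does not depend on $N$.}

Fix a large $n$. Write $g=u_1\cdots u_k$ with $k=\lceil N/n\rceil$ and $|u_i|\le n+C$. Let $R$ bound the word length of $\chi\varphi(u)$ in $D_\infty$ for $|u|\le n+C$. Choose $\varepsilon_i\in\{1,\tilde e_1,\tilde e_2\}$ inductively so that $\chi\varphi(\varepsilon_1u_1\cdots\varepsilon_iu_i)$ has word length at most $R+1$. This is possible because cancellation between two reduced words of $D_\infty$, once started, exhausts one of them. If there is no cancellation, we insert the first letter of $\chi\varphi(u_i)$.

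Apply Lemma \ref{marker} to the Cayley tree of $F$, the normal subgroup $M\cap\ker\chi\varphi$ and the sequence $(\varepsilon_iu_i)$, with $Z=\ker\varphi$ and $q$ the identity. The hypotheses hold because this subgroup maps onto a nontrivial normal subgroup of $F$. Then append a word in $\tilde e_1,\tilde e_2$ with at most $R+1$ letters that makes the image in $D_\infty$ trivial. Call the result $\hat g$.

Only elements of $M$ were inserted, so $\alpha(\hat g)=\alpha(g)$. The element $\varphi(\hat g)$ is read along a loop in $\Theta$ that stays in a ball $\Theta'$ depending only on $n$. We have $|\hat g|\le k(n+C)+C_n$, and $\varphi(\hat g)$ leaves at most $C_n(Cn)^k$ choices for $\varphi(g)$, where $C$ does not depend on $n$. For large $n$ this gives Step 1.

\smallskip\noindent\textbf{Step 2.} \textit{The homomorphisms.} Choose one edge from each double edge of $\Theta$ to form a spanning tree. This gives a basis of $\ker\chi$ containing a basis of $F'$. Four of the remaining $e_1$-edges outside $\Theta'$ give four more basis elements. They generate a subgroup $H\le\langle e_1,e_2\rangle\le\varphi(M)$, and $\langle F',H\rangle=F'*H$. By Hall's theorem, $F'*H$ is a retract of a finite index subgroup $F_1<F$. Put $G_1=\varphi^{-1}(F_1)$. It does not depend on $\epsilon$.

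Embed $F'$ in $\mathrm{SL}_2(\mathbb Z)$. For a prime $p$ let $E_p=\mathrm{SL}_2(\mathbb Z/p)$. Map $F'*H$ to $\Lambda_{E_p}$ by reducing $F'$ modulo $p$ and sending the basis of $H$ to $a,b,c,d$. For $j\ge1$ let $\psi_p$ be the composition
$$G_1\xrightarrow{\ \varphi\ }F_1\to F'*H\to\Lambda_{E_p}\xrightarrow{\ \Psi_j\ }\Lambda_{E_p}\wr\mathrm{Sym}(\{0,1\}^{3j}).$$
The image of $g\in G_1$ in $\Lambda_{E_p}$ has $\nu\le C|g|+C$, with $C$ independent of $p$ and $j$. By Lemma \ref{grig}(1),
\begin{equation}\label{small}
\delta(\psi_p)\le C(2/3)^j\log(4p^3).
\end{equation}

\smallskip\noindent\textbf{Step 3.} \textit{Decoding.} Put $N=28^j$. For $g\in B(N+C)$, the element $\varphi(\hat g)$ has word length $O(N)$ in $F'$, which is undistorted in $F$. So its matrix entries are at most $e^{O(N)}$ in absolute value. By Chebyshev's bound, the product of the primes up to $x$ exceeds $e^{x/2}$ for large $x$. Hence these matrices are determined by their reductions modulo the primes $p\le C'N$, for some $C'$ independent of $j$. Let $\psi$ consist of the corresponding $\psi_p$. By \eqref{small}, each has $\delta(\psi_p)=O(j(2/3)^j)$, which is at most $\epsilon$ for large $j$.

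Choose $\mu\in M\cap G_1$ with $|\mu|\le C\cdot27^j$, such that $\varphi(\mu)\in H$ spells $w_j$. Write $g\in B(kN)$ as $g_1\cdots g_k$ with $g_i\in B(N+C)$, and put
$$\tilde g=\hat g_1\mu\,\hat g_2\mu\cdots\hat g_k\mu\in G_1.$$
By \eqref{code}, $\alpha(\tilde g)=\alpha(g)$, and $|\tilde g|\le(1+2\eta)kN$ for large $j$. By Lemma \ref{grig}(2), $\psi_p(\tilde g)$ determines each $\varphi(\hat g_i)$ modulo $p$. So $\psi(\tilde g)$ determines each $\varphi(\hat g_i)$, and for large $j$ it leaves at most $e^{2\eta kN}$ choices for $\varphi(g)$. Letting $k\to\infty$, we get
$$\delta(\alpha,\varphi)\le2\eta+(1+2\eta)\,\delta(\alpha,\psi).$$
As $\delta(\alpha,\psi)\le\delta_G$, it remains to rescale $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pieces}]
Embed a finite index subgroup of $G$ in some $A_\Gamma$. Apply Lemma \ref{raag} once for each vertex, each time adding the new $\bar\varphi$ to $\alpha$. After passing to a smaller finite index subgroup, we obtain homomorphisms $\varphi_1,\dots,\varphi_l$ to free groups with $\delta(\varphi_1,\dots,\varphi_l)\ge\delta_G-\eta/2$.

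Replace the $\varphi_i$ one at a time by Lemma \ref{replace}. At each step, let $\alpha$ be the tuple of all other current homomorphisms, allow a loss of $\eta/2l$, and use $\epsilon/[G:G_1]$ in place of $\epsilon$. We end with $\psi_1,\dots,\psi_m$ such that $\delta(\psi_1,\dots,\psi_m)\ge\delta_G-\eta$. By Lemma \ref{basic}, the subgroups $N_i=N(\psi_i)$ are as required.
\end{proof}

\section{Proofs of the main results}\label{S5}

\subsection{Proof of Theorem \ref{A}}
Fix $\ell_0$ large. By growth tightness, $\delta_{G/N_\R}<\delta_G$. Let
$$\max\{\delta_G/2,\ \delta_{G/N_\R}\}<\sigma<\delta_G.$$
List $\R=\{r_1,r_2,\dots\}$ by increasing level, and put $T_n=\{r_i:i>n\}$. We first claim that for $I\subset\{r_1,\dots,r_{n-1}\}$,
\begin{equation}\label{kakeya}
P_{I\cup\{r_n\}}(\sigma)<\infty\quad\Longrightarrow\quad P_{I\cup T_n}(\sigma)<\infty.
\end{equation}
Let $\ell$ be the level of $r_n$. Since $T_n$ contains all relators of level $\ell+1$, Proposition \ref{lower} gives $P_{I\cup\{r_n\}\cup T_n}(\sigma)\le C\ell^{-3}e^{\sigma\ell/2}$. The product of this with $|r_n|^2e^{-\sigma|r_n|/2}$ is at most $C/\ell_0\le\kappa$. Proposition \ref{upper} with $J=\{r_n\}$ now proves \eqref{kakeya}.

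Put $I_0=\emptyset$. Let $I_n=I_{n-1}\cup\{r_n\}$ if the series of this set diverges at $\sigma$, and $I_n=I_{n-1}$ otherwise. By \eqref{kakeya} and induction,
$$P_{I_n}(\sigma)=\infty,\qquad P_{I_n\cup T_n}(\sigma)<\infty\qquad(n\ge0).$$
Let $I=\bigcup I_n$. If $P_I(\sigma)$ were finite, Proposition \ref{upper} with $J=I\setminus I_n$ would give $P_{I_n}(\sigma)<\infty$ for large $n$. So $P_I(\sigma)=\infty$. In particular $I$ never equals $I_n\cup T_n$, so $r_n\notin I$ for infinitely many $n$.

Take such an $n$, with $r_n$ of level $\ell$, and let $J=T_{n-1}\setminus I$. Then $I\cup J=I_n\cup T_n\cup\{r_n\}$, so $P_{I\cup J}(\sigma)\le Ce^{\sigma\ell/2}$ by Proposition \ref{lower}. For $s\in(\sigma,\delta_G]$ it follows that
$$P_{I\cup J}(s)\sum_{r\in J}|r|^2e^{-s|r|/2}\le C\ell^5e^{-(s-\sigma)\ell/2}.$$
This tends to $0$ as $n\to\infty$, so $P_I(s)<\infty$ by Proposition \ref{upper}. Hence $\delta_{G/N_I}=\sigma$. The quotient is proper because $\sigma<\delta_G$.

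In the relatively hyperbolic cases, we may assume that $\mathcal P$ has an infinite member, by adjoining a maximal elementary subgroup. For large $\ell_0$, the group $K_I$ avoids any given finite subset of $F\setminus\{1\}$. By the Dehn filling theorem \cite[Theorem 1.1]{Osin}, the members of $\mathcal P$ and $F/K_I$ embed in $G/N_I$, which is hyperbolic relative to them.

Finally, suppose that the action is cusp-uniform. Horoballs have bounded projections to the cosets of $F$. So we may choose $A$ so large that $d_Y(1,p)\le A$ for all $Y$ and all $p$ in a finite set of representative parabolic subgroups $P$. Then $p$ is $I$-reduced and $\mathcal C(p)$ contains no coset. By Lemmas \ref{taut} and \ref{lift}, $p$ is the shortest element of $pN_I$. Thus $P$ has the same growth rate in the quotient as in $G$, and the parabolic gap property holds once $\sigma>\max\delta_P$. \qed

\subsection{Proof of Theorem \ref{B}}
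We prove the statement for any $G\in\V$ with a coarsely geodesic length. Let $0\le\sigma<\delta_G$ and $\epsilon>0$. Take $N_1,\dots,N_m$ from Proposition \ref{pieces} with $\eta<\delta_G-\sigma$. By Lemma \ref{basic}(1), the growth rates of the groups $G/(N_1\cap\dots\cap N_i)$ start from $0$ at $i=0$ and increase in steps of at most $\epsilon$. The last one exceeds $\sigma$. So $G$ has a quotient in $\V$ with growth rate in $(\sigma,\sigma+\epsilon]$.

The length on this quotient is again coarsely geodesic, so we can repeat. We obtain successive quotients $G\to G_1\to G_2\to\cdots$ with $\sigma<\delta_{G_i}\le\sigma+1/i$. By Lemma \ref{basic}(3), their direct limit has growth rate $\sigma$. \qed

\subsection{Proof of Theorem \ref{C}}
Let $\sigma<\delta_G$. By the large tree theorem \cite[\S7.2]{Y22}, there is a set $\mathcal T\subset G$ of growth rate at least $\sigma$ such that the geodesics $[o,go]$ with $g\in\mathcal T$ enter horoballs only to bounded depth. So their projections $d_U(o,go)$ to horoballs $U$ are uniformly bounded.

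Let $P_1,\dots,P_m$ represent the maximal parabolic subgroups. By Einstein \cite[Theorem 2]{Ein}, there are finite index subgroups $\dot P_i<P_i$ with the following property. If $K_i\lhd P_i$ has finite index and lies in $\dot P_i$, and $N$ is the normal closure of all $K_i$, then $G/N$ is hyperbolic and virtually special. So $G/N\in\V$. As $G$ is residually finite, the $K_i$ can be chosen to avoid any finite set of nontrivial elements.

Proposition \ref{shorten} therefore applies, with arbitrarily large $L$, to the system of horoballs together with the points of $G$. If $g\ne g'$ and $gN=g'N$, it gives a horoball $U$ with $d_U(go,g'o)>L/10$. For large $L$ this shows that $\mathcal T$ injects into $G/N$. Hence $\delta_{G/N}\ge\sigma$.

The stabilizer in $N$ of a horoball acts cocompactly on its horosphere. If $g$ is shortest in $gN$, all $d_U(o,go)$ are thus uniformly bounded, since otherwise an element of $N$ stabilizing $U$ would shorten $g$. So $[o,go]$ stays uniformly close to $Go$, and the length on $G/N$ is coarsely geodesic. By the previous subsection, $G/N$ has a quotient of growth rate $\sigma$. \qed

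\subsection{Proof of Proposition \ref{D}}
(1) Let $\kappa$ be a Kazhdan constant for the generating set. If $Q$ is an infinite quotient, then $\ell^2(Q)$ has no nonzero invariant vector. So for each ball $B$ in $Q$, some generator $x$ satisfies $\sharp(xB\,\triangle\,B)\ge\kappa^2\,\sharp B$. Hence $\delta_Q\ge\log(1+\kappa^2/2)$.

(2) Let $K$ be a finitely generated simple group of exponential growth, such as Thompson's group $V$, with word balls $B_K(R)$ and growth rate $\delta>0$. Generate $G=K*\mathbb Z/2$ by $B_K(R)\setminus\{1\}$ and the involution. Then $\delta_G\le\log\sharp B_K(R)=R\delta+o(R)$. An infinite quotient of $G$ contains $K$, so its growth rate is at least $R\delta$. Take $R$ large. \qed

\end{document}
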